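# Asymptotic behaviour for critical mass in the two-dimensional parabolic-parabolic Keller-Segel model

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the plane, solutions of the parabolic-elliptic Keller-Segel system with mass $8\pi$ and finite second moment blow up in infinite time. For the parabolic-parabolic system, the large time behaviour at this mass has remained open. We determine the rate for radial solutions, for every relaxation time $\varepsilon>0$ and with no smallness or closeness assumption. These solutions do not blow up: they decay. If $\varepsilon>1/2$, the maximum of the density is of order $1/t$. If $\varepsilon\le1/2$, the density approaches a dilating stationary profile and its maximum is $t^{-2\varepsilon+o(1)}$.

## 1. Introduction and main results

When the chemo-attractant relaxes on a time scale $\varepsilon>0$, the Keller-Segel model takes the form
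$$
\begin{cases}
u_t=\Delta u-\nabla\cdot(u\nabla v) & x\in\mathbb R^2,\ t>1,\\
\varepsilon\,v_t=\Delta v+u & x\in\mathbb R^2,\ t>1,\\
(u,v)(\cdot,1)=(u_0,v_0).
\end{cases}\tag{1}
$$
Starting at $t=1$ saves a shift in the formulas. Our standing assumptions are
$$
u_0,\ v_0\ \text{ are radial Schwartz functions},\qquad u_0\ge0,\qquad \int_{\mathbb R^2}u_0\,dx=8\pi.\tag{2}
$$
The mass is conserved, and $8\pi$ is its critical value. Below it, solutions are global [7, 16]. Above it, some solutions blow up in finite time [18]. At the critical mass, global existence was obtained under additional conditions in [16], and recently for general data by Hosono [15].

The critical case is well understood for the parabolic-elliptic system, that is, for $\varepsilon=0$. Its stationary solutions are the translates of
$$
Q_\lambda(x)=\frac{8\lambda^2}{(\lambda^2+|x|^2)^2},\qquad\lambda>0 .
$$
Solutions with finite second moment concentrate as $t\to\infty$ [3]. They do so along $Q_{\lambda(t)}$, with $\lambda(t)^2$ of order $1/\log t$. This was proved for suitable data in [14, 13], and for all data by Buseghin and Collot [5]; see [6] for the classification of radial solutions.

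For $\varepsilon>0$, the available asymptotic results are perturbative. They give convergence to a self-similar solution for small data [12], or for subcritical mass and small $\varepsilon$ [11]. Self-similar solutions have mass less than $8\pi$ when $\varepsilon\le1/2$, while larger masses occur for large $\varepsilon$ [17, 1]. To our knowledge, it was not known whether solutions of (1)-(2) are bounded.

Let $\lambda(t)$ be the radius of the centred disc which carries half of the mass of $u(t)$, and set
$$
V(t)=\frac1{2\pi}\int_{\mathbb R^2}|x|^2u\,dx,\qquad A(t)=\frac{V(t)}t .
$$
Thus $2\pi A$ is the second moment of the density $t\,u(\sqrt t\,x,t)$ in self-similar variables. We write $f\asymp g$ if $f/g$ stays between two positive constants.

**Theorem 1.** *Let $\varepsilon>0$ and assume (2). The solution of (1) is global, and the following holds as $t\to\infty$.*

*(i) If $\varepsilon>1/2$, then $\|u(t)\|_{L^\infty}\asymp1/t$ and $V(t)\asymp t$.*

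*(ii) If $\varepsilon\le1/2$, then $A(t)\to0$, $V(t)=t^{2\varepsilon+o(1)}$, and*
$$
\|u(t)-Q_{\lambda(t)}\|_{L^1}\to0,\qquad \|u(t)\|_{L^\infty}\asymp\lambda(t)^{-2}\asymp\frac{\log(t/V(t))}{V(t)} .
$$
*For $\varepsilon<1/2$, more precisely, $\lambda(t)^2=t^{2\varepsilon}\exp\big(O((\log t)^{2/3})\big)$.*

*In particular $\|u(t)\|_{L^\infty}=t^{-\min\{2\varepsilon,1\}+o(1)}$, and $t\,\|u(t)\|_{L^\infty}$ is bounded if and only if $\varepsilon>1/2$.*

**Remark 1.** The exponent has a simple heuristic explanation. At time $t$, the chemo-attractant has only reached the distance $\sqrt{t/\varepsilon}$. Its missing part acts on a concentrated density as a repulsive force $\varepsilon x/t$. At the critical mass, diffusion and self-attraction cancel in the equation for $V$, which leaves $V'\approx2\varepsilon V/t$. The difficulty is to control the memory term that this argument ignores.

Our proof has points in common with the work of Blanchet, Dolbeault, Escobedo and Fernández [4] on the parabolic-elliptic system with small mass. They bound a scale-invariant quantity by the *method of the trap*, an inequality between the times $t$ and $2t$ which closes on itself, and then get a rate from a spectral gap. We use such an inequality at the end of the proof of Lemma 3. The main argument differs from theirs in two respects.

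1. The spectral gap is replaced by an entropy-entropy production estimate which loses an iterated logarithm (Section 4).
2. Our trap is applied to the ratio between the past and present values of $V$ (Section 5). Its small parameter is not the mass but $1/\log(t/V)$. This gain comes from the infinite second moment of $Q_\lambda$, and it beats the loss above.

## 2. Estimates of $u(t)$ in $L^\infty(\mathbb R^2)$

By the standard local theory (see [7, 16]), (1)-(2) has a unique maximal solution on an interval $[1,T^*)$. It is radial, smooth and rapidly decreasing, and $u>0$ for $t>1$. If $T^*<\infty$, then $\|u(t)\|_{L^\infty}$ is unbounded. After a shift in time we may assume $u_0>0$. The letters $c$, $C$ denote positive constants which depend only on $\varepsilon$ and the data.

We use cumulated masses, as in [1]. With $r=|x|$, put
$$
m(r)=\int_0^ru\,\rho\,d\rho,\qquad w=4-m,\qquad\mu=r^2u=r\,m_r,\qquad\nu=\tfrac12\,m\,w .
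$$
The measure $dm=u\,r\,dr$ has mass $4$. We have $m(\lambda)=2$, $\nu\le 2$ and $V=\int r^2dm=2\int w\,r\,dr\ge2\lambda^2$. The profiles $Q_\lambda$ are the solutions of $\mu=\nu$. Define
$$
\mathcal F=\int_0^\infty\varphi\,\frac{dr}r,\qquad\varphi=\mu\log\frac\mu\nu-\mu+\nu\ \ge\ (\sqrt\mu-\sqrt\nu)^2 .
$$
Up to a factor, $\mathcal F$ is the deficit in the logarithmic Hardy-Littlewood-Sobolev inequality [10] for radial functions; see also [8]. Since $\int\log\nu\,dm=\int_0^4\log\frac{m(4-m)}2\,dm$ is a numerical constant,
$$
\mathcal F=\int\log\mu\,dm+\int\nu\,\frac{dr}r+\text{const}.\tag{3}
$$
Finally, set $\sigma=\varepsilon v_t=\Delta v+u$, and let $\|\cdot\|$ be the norm of $L^2(r\,dr)$.

**Lemma 2.** *We have*
$$
\int\log_+\mu\,dm+\int_0^\lambda m\,\frac{dr}r+\int_\lambda^\infty w\,\frac{dr}r\le C(1+\mathcal F).\tag{4}
$$
*Moreover, $\|u-Q_\lambda\|_{L^1}\to0$ along any sequence of densities for which $\mathcal F\to0$.*

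*Proof.* Pointwise, $\nu\le2\varphi+2\mu$ and $\mu\log_+\mu\le\varphi+2\mu$. Also $m\le\nu$ for $r\le\lambda$, and $w\le\nu$ for $r\ge\lambda$. This gives (4).

If $\mathcal F\to0$, then $\int|\mu-\nu|\,dr/r\to0$ by the Cauchy-Schwarz inequality. In the variable $y=\log(r/\lambda)$,
$$
m_y=\tfrac12m(4-m)+(\mu-\nu),\qquad m|_{y=0}=2 .
$$
By Gronwall's lemma, $m\to4/(1+e^{-2y})$ locally uniformly. Hence $\mu\to r^2Q_\lambda$ in $L^1_{\rm loc}(dy)$. The convergence holds in $L^1(dy)$ because the masses are equal. $\square$

**Lemma 3.** *Let $I=[t-\rho^2,t]\subset[1,T^*)$. Assume that $\mathcal F\le K$ and $\lambda\ge\rho$ on $I$, and that $\int_I\|\sigma\|^2ds\le K$. Then $\|u(t)\|_{L^\infty}\le C(K)\,\rho^{-2}$.*

*Proof.* By scaling and translation in time, we may take $\rho=1$ and $I=[0,1]$. The data are then given at a time $\le0$, and $\|\nabla v_0\|_{L^2}$ is unchanged.

Since $\log_+u\le\log_+\mu+2\log_+(\lambda/r)$, (4) bounds $\int u\log_+u\,dx$ on $I$. As in [2], for $k>1$ the Gagliardo-Nirenberg inequality applied to $(u-k)_+$ gives
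$$
\|u\|_{L^3}^3\le\frac C{\log k}\,\|\nabla u\|_{L^2}^2+Ck^2 .
$$
The function $y=\|u\|_{L^2}^2$ satisfies
$$
y'+2\|\nabla u\|_{L^2}^2=\int u^2(u-\sigma)\,dx\le\|u\|_{L^3}^3+C\|\sigma\|\,\|u\|_{L^2}\|\nabla u\|_{L^2}.
$$
Taking $k$ large and using Nash's inequality, we get $y'+cy^2\le C+C\|\sigma\|^2y$. Hence $y\le C$ on $[1/4,1]$.Next, $\|\nabla e^{\tau\Delta}u\|_{L^8}\le C\min\{\tau^{-7/8}\|u\|_{L^2},\tau^{-11/8}\|u\|_{L^1}\}$ and $\|\nabla e^{\tau\Delta}v_0\|_{L^8}\le C\tau^{-3/8}\|\nabla v_0\|_{L^2}$. Duhamel's formula for $v$ therefore gives $\|\nabla v\|_{L^8}\le C$ on $[1/2,1]$, and so $\|u\nabla v\|_{L^4}\le C\|u\|_{L^\infty}^{7/8}$ there.

We conclude as in [4]. Let $\psi=\sup_{0<s\le1/2}s\,\|u(\tfrac12+s)\|_{L^\infty}$. Duhamel's formula for $u$ yields
$$
\psi\le C+C\psi^{7/8}\sup_{s\le 1/2}\ s\int_0^s(s-\tau)^{-3/4}\tau^{-7/8}d\tau\le C+C\psi^{7/8},
$$
and $\psi\le C$. $\square$

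## 3. Energy and moment estimates in the self-similar scale

Let $z(r)=\int_0^r\sigma\rho\,d\rho$, so that $r v_r=z-m$. Let $a=v_r-u_r/u$ be the velocity of the cells. Then
$$
m_t=-r\,u\,a,\qquad a=\frac zr-g,\qquad g:=\frac{u_r}u+\frac mr .
$$
Put
$$
G^2=\int g^2dm,\qquad\gamma=G\sqrt V,\qquad V_R=\int\min\{r^2,R^2\}\,dm=2\int_0^Rw\,r\,dr .
$$
A differentiation shows that
$$
E(r):=\mu-\nu=\int_0^r\rho\,g\,dm,\qquad\text{so}\qquad|E|\le Gr\sqrt m,\qquad|E|\le G\sqrt{V_r}\le\gamma .\tag{5}
$$
Because the mass is critical, $E(\infty)=0$. Hence
$$
V'=2\int r\,a\,dm=2\int z\,dm .\tag{6}
$$

The function $\sigma$ has mass $8\pi$ and solves $\sigma_t=\Delta\sigma/\varepsilon+u_t$. We call *background* a radial Schwartz solution $\beta$ of $\varepsilon\beta_t=\Delta\beta$ with mass $8\pi$. Given $\beta$, we set $z_\beta=\int_0^r\beta\rho\,d\rho$, $\tilde\sigma=\sigma-\beta$, $\tilde z=z-z_\beta$, and
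$$
\mathcal E_\beta=\mathcal F+\frac12\int\tilde z^2\,\frac{dr}r,\qquad\mathcal D_\beta=\int a^2dm+\frac1\varepsilon\|\tilde\sigma\|^2 .
$$
The Cauchy-Schwarz inequality gives
$$
|\tilde z|\le Cr\sqrt{\mathcal D_\beta},\qquad G^2\le C\mathcal D_\beta+C\int\frac{z_\beta^2}{r^2}\,dm .\tag{7}
$$
By Plancherel's theorem, $\int\tilde z^2dr/r$ is a multiple of $\int|\hat{\tilde\sigma}|^2|\xi|^{-2}d\xi$. The main example of a background is
$$
\Gamma=\frac{2\varepsilon}t\,e^{-\varepsilon r^2/4t},\qquad z_\Gamma=4\big(1-e^{-\varepsilon r^2/4t}\big)\le\min\Big\{4,\frac{\varepsilon r^2}t\Big\}.
$$

**Lemma 4.** *For any background,*
$$
\mathcal E_\beta'=-\mathcal D_\beta+\int\frac{z_\beta}r\,a\,dm\le-\frac12\mathcal D_\beta+\frac12\int\frac{z_\beta^2}{r^2}\,dm.\tag{8}
$$

*Proof.* From (3),
$$
\mathcal F'=\int\Big(\frac{u_r}u+\frac2r\Big)a\,dm-\int\frac{2-m}r\,a\,dm=\int g\,a\,dm=-\int a^2dm+\int\frac zr\,a\,dm .
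$$
Since $\tilde z_t=r\tilde\sigma_r/\varepsilon+m_t$, the derivative of $\frac12\int\tilde z^2dr/r$ is $-\|\tilde\sigma\|^2/\varepsilon-\int(\tilde z/r)\,a\,dm$. Add the two identities. $\square$

This is the usual free energy identity [7], written relative to $\beta$. We shall also use the moments $Y_k=\int r^kdm$ and the function $f=\hat u-8\pi$. By radial symmetry,
$$
|f(\xi)|\le C\min\{|\xi|\sqrt V,\ |\xi|^2V\}.\tag{9}
$$

**Proposition 5.** *On $[1,T^*)$, and for $2\le k\le10$,*
$$
\mathcal E_\Gamma(t)+A(t)+\int_t^{\min\{2t,T^*\}}\mathcal D_\Gamma\,ds\le C,\qquad Y_k(t)\le Ct^{k/2}.\tag{10}
$$
*There is also a constant $q>0$ such that*
$$
A(t_2)\ge c\,(t_1/t_2)^q\,A(t_1)^6\qquad\text{for }1\le t_1\le t_2<T^*.\tag{11}
$$

*Proof.* We first check that
$$
\mathcal F\le C(1+\gamma).\tag{12}
$$
By (5), $\mu\le2+\gamma$ and $\nu\le\mu+2Gr$. We use the latter bound for $r\le\sqrt V$, and $\nu\le2w$ for $r\ge\sqrt V$. This gives $\int\nu\,dr/r\le5+2\gamma$, and (12) follows from (3).

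Take $\beta=\Gamma$. Since $z_\Gamma^2/r^2\le C/t$, (7) yields $\gamma\le C(1+t\mathcal D_\Gamma+A)$. Duhamel's formula gives $|\hat v|\le Ct$. Thus $\hat{\tilde\sigma}=f+(8\pi-\hat\Gamma)-|\xi|^2\hat v$ is bounded by $C(|\xi|\sqrt V+t|\xi|^2)$. Splitting the frequencies at $|\xi|^2=1/t$, we obtain $\int\tilde z^2dr/r\le C(1+t\mathcal D_\Gamma+A)$. Therefore $K=\mathcal E_\Gamma+A/8$ satisfies
$$
K\le C(1+t\mathcal D_\Gamma+A).
$$
On the other hand, (8) and $V'\le2\sqrt{\mathcal D_\Gamma V}$ give
$$
tK'\le C-\tfrac14\,t\mathcal D_\Gamma-\tfrac1{16}A .
$$
Hence $tK'\le C-cK$, and $K$ is bounded. An integration proves the first part of (10).

An integration by parts shows that
$$
Y_k'=k\int r^{k-2}(k-m+z_\Gamma+\tilde z)\,dm .\tag{13}
$$
By (7) and Hölder's inequality, $y=Y_k^{1/k}$ satisfies $y'\le C/y+C\sqrt{\mathcal D_\Gamma}$. The derivative of $\sqrt{y^2+t}$ is then at most $Ct^{-1/2}+C\sqrt{\mathcal D_\Gamma}$, and so $y\le C\sqrt t$.

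For $k=6$, (13) gives
$$
Y_6'\ge12\,Y_4-C\sqrt{\mathcal D_\Gamma Y_4Y_6}\ge-C\mathcal D_\Gamma Y_6 .
$$
Hence $Y_6(t_2)\ge c\,(t_1/t_2)^CY_6(t_1)$. Estimate (11) follows from $V\ge Y_6^2/Y_{10}$ at time $t_2$ and $Y_6\ge V^3/16$ at time $t_1$. $\square$

**Corollary 6.** *The solution is global. If $\inf_{t\ge1}A(t)>0$, then $\|u(t)\|_{L^\infty}\le C/t$.*

*Proof.* Assume $A\ge\eta>0$ on $[1,T^*)$. By (11), this is the case if $T^*<\infty$. We have $V\le4r^2+\sqrt{Y_4\,w(r)}$ for every $r$. For $r^2=\eta t/8$, this gives $w(r)\ge c\eta^2$. By (4) and (10), $w(r)\log(r/\lambda)\le C$, whence $\lambda(t)\ge c(\eta)\sqrt t$.

Since $\|\Gamma\|^2\le C/t$, (10) also bounds the integral of $\|\sigma\|^2$ over $[t/2,t]\cap[1,T^*)$. Lemma 3 applies with $\rho^2=\min\{c(\eta)^2t/2,\ t/2,\ t-1\}$, and both claims follow. $\square$

## 4. An entropy-entropy production estimate

Time is fixed in this section. We set $\Lambda=\|w\|$, so that $\Lambda^2\le2V$.

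**Proposition 7.** *There is a numerical constant $\gamma_0\in(0,e^{-3})$ such that, if $\gamma\le\gamma_0$, then for all $R>0$*
$$
\lambda^2+\Lambda^2\le\frac{CV}{\log(1/\gamma)},\tag{14}
$$
$$
V_R\le C\big(\lambda^2\log(2+R/\lambda)+R^4G^2\big),\tag{15}
$$
$$
\mathcal F\le C\,\gamma\,\log\log(1/\gamma).\tag{16}
$$

*Proof.* **The tail.** The definition of $E$ can be rewritten as
$$
r\,w_r=-\Big(2-\frac w2\Big)w-E,\qquad\text{or}\qquad r^2w(r)=\int_0^r\Big(\frac{w^2}2-E\Big)\rho\,d\rho .\tag{17}
$$
For $r\ge\lambda$ we have $rw_r\le-w+\gamma$. Thus $w\le2\lambda/r+\gamma$, and $w\le1$ for $r\ge4\lambda$. In the latter range, $rw_r\le-\frac32w+G\sqrt{V_r}$. As $V_r$ increases with $r$, we deduce that $w\le C\min\{1,\lambda/r\}^{3/2}+G\sqrt{V_r}$ for all $r$. Inserting this in the second form of (17) gives
$$
w(r)\le C\Big(\frac{\lambda^2}{r^2}+G\sqrt{V_r}\Big)\le C\Big(\frac{\lambda^2}{r^2}+\gamma\Big).\tag{18}
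$$
Since $w\ge2$ on $[0,\lambda]$, the same identity gives $r^2w\ge\lambda^2-\gamma r^2/2$ for $r\ge\lambda$. Hence
$$
w(r)\ge\frac{\lambda^2}{2r^2}\qquad\text{for }\lambda\le r\le r_1:=\frac\lambda{\sqrt\gamma}.\tag{19}
$$

From (19) we get $V\ge\frac12\lambda^2\log(1/\gamma)$. From (18) we get $w^2\le C\min\{1,\lambda/r\}^4+C\gamma w$, and so $\Lambda^2\le C(\lambda^2+\gamma V)$. This proves (14). Integrating (18) gives $V_R\le C\lambda^2\log(2+R/\lambda)+CR^2G\sqrt{V_R}$, which implies (15).

**The entropy for $r\le r_1$.** Here we use $\varphi\le E^2/\nu$. For $r\le\lambda$, this is at most $G^2r^2$, by (5). For $\lambda\le r\le r_1$, it is at most $2\gamma^2r^2/\lambda^2$, by (19). Hence $\int_0^{r_1}\varphi\,dr/r\le C\gamma$.

**The entropy for $r\ge r_1$.** Here $\varphi\le2w+\mu\log_+(\mu/w)$ and $w\le C\min\{\gamma,V/r^2\}$. Set $r_2=\sqrt{V/\gamma}\ge r_1$. Since
$$
u(r)=\int_r^\infty\Big(\frac m\rho-g\Big)\frac{dm}\rho\le\frac{4w}{r^2}+\frac{G\sqrt w}r,
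$$
we have $\log_+(\mu/w)\le2+G^{1/2}r^{1/2}w^{-1/4}$. An integration by parts gives
$$
\int_{r_1}^\infty\log_+\frac\mu w\,dm\le C\gamma+CG^{1/2}\Big(r_1^{1/2}\gamma^{3/4}+\int_{r_1}^\infty\frac{w^{3/4}}{r^{1/2}}\,dr\Big)\le C\gamma+CG^{1/2}\gamma^{3/4}r_2^{1/2}\le C\gamma .
$$
We also have $\int_{r_2}^\infty w\,dr/r\le C\gamma$.

It remains to bound $J=\int_{r_1}^{r_2}w\,dr/r$. Let $X=V/\lambda^2=(r_2/r_1)^2$ and $L=\log(1/\gamma)$. If $X\le L^2$, then $J\le C\gamma\log X\le C\gamma\log L$. If $X>L^2$, we combine (18) with (15):
$$
w(r)\le C\Big(\frac{\lambda^2}{r^2}+G\lambda\sqrt{L+\log X}+G^2r^2\Big)\qquad\text{for }r\le r_2 .
$$
Since $G\lambda=\gamma X^{-1/2}$, this gives
$$
J\le C\gamma\Big(1+X^{-1/2}\sqrt{L+\log X}\,\log X\Big)\le C\gamma .\qquad\square
$$

The right-hand side of (16) increases with $\gamma$. Together with (12), this shows that for every value of $\gamma$ and every $\alpha\in(0,\gamma_0]$,
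$$
\mathcal F\le C(\gamma+\alpha)\log\log(1/\alpha).\tag{20}
$$

## 5. A trap for the second moment

For $T\ge4$, set $\bar V=\max_{[T/4,2T]}V$ and $\alpha=\bar V/T$. If $\alpha<1$, define
$$
\ell=\log\frac1\alpha,\qquad\vartheta(T)=\ell^{-1/3}+\frac1T+\frac1{T^2}\int_1^TV\,ds,\qquad R^2=T\,\ell^{-2/3}.
$$
Otherwise set $\vartheta(T)=\infty$. We shall use the truncated moment
$$
Z_R=\int\frac{r^2}{1+r^2/R^2}\,dm\ \le V_R ,
$$
which increases with $R$.

**Proposition 8.** *If $\vartheta=\vartheta(T)$ is small enough, there is a function $\omega\ge0$ with $\int_T^{2T}\omega\,dt\le C\vartheta\bar V$ such that, on $[T,2T]$,*
$$
\mathcal F\le C\alpha\log^2\ell,\tag{21}
$$
$$
-\omega\le V'\le\frac{2\varepsilon}t\,V+\omega,\tag{22}
$$
$$
Z_R'\ge\frac{2\varepsilon}t\,Z_R+\frac12\,w(R)-\omega.\tag{23}
$$
*If in addition $Z_R\ge\kappa\bar V$ on $[T,2T]$, and if $\vartheta$ is small enough depending on $\kappa>0$, then $c(\kappa)\bar V/\ell\le\lambda^2\le C\bar V/\ell$ on $[T,2T]$.*

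*Proof.* **Step 1: the background.** Let $T_0=T/4$ and
$$
\beta(t)=e^{(t-T_0)\Delta/\varepsilon}\big(8\pi\delta_0+\Delta v(T_0)\big),\qquad t\in[T/2,2T].
$$
Write $H(\tau)=e^{-\tau|\xi|^2/\varepsilon}$. Duhamel's formula for $v$ gives
$$
\hat{\tilde\sigma}(t)=f(t)-\frac{|\xi|^2}\varepsilon\int_{T_0}^tH(t-s)f(s)\,ds,
$$
$$
(\hat\beta-\hat\Gamma)(t)=H(t-1)\Big(8\pi\big(1-H(1)\big)-|\xi|^2\hat v_0\Big)-\frac{|\xi|^2}\varepsilon\int_1^{T_0}H(t-s)f(s)\,ds .
$$
By (9), the first formula gives $|\hat{\tilde\sigma}|\le C|\xi|\sqrt{\bar V}$. Splitting the frequencies at an arbitrary radius and optimising, we find
$$
\int\tilde z^2\,\frac{dr}r\le C\sqrt{\mathcal D_\beta\bar V}.
$$
The second formula gives $\|\beta-\Gamma\|_{L^\infty}\le CT^{-2}+CT^{-3}\int_1^{T_0}V\,ds$. Hence
$$
|z_\beta-z_\Gamma|\le C\vartheta\,r^2/T .\tag{24}
$$
Thus the distant past is contained in $\beta$, and $\tilde\sigma$ depends only on the recent values of $u$.

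**Step 2: the dissipation.** Write $\mathcal E=\mathcal E_\beta$ and $\mathcal D=\mathcal D_\beta$. By (24), $|z_\beta|\le Cr^2/T$. Then (7) gives
$$
G^2\le C(\mathcal D+\alpha/T),\qquad\gamma\le C\big(\sqrt{\mathcal D\bar V}+\alpha\big).\tag{25}
$$
From (20), Step 1 and (8), we obtain
$$
\mathcal E\le C\big(\sqrt{\mathcal D\bar V}+\alpha\big)\log\ell,\qquad\mathcal E'\le-\tfrac12\mathcal D+C\alpha/T .
$$
Let $\chi(t)=\min\{1,2t/T-1\}$. For $t\in[T,2T]$,
$$
\mathcal E(t)+\frac12\int_{T/2}^t\chi^2\mathcal D\,ds\le C\alpha+\frac CT\int_{T/2}^T\chi\,\mathcal E\,ds\le C\alpha\log^2\ell+\frac14\int_{T/2}^T\chi^2\mathcal D\,ds .
$$
This proves (21), and also
$$
\int_T^{2T}\mathcal D\,dt\le C\alpha\log^2\ell .\tag{26}
$$

At the times where $\gamma\le\sqrt\alpha$, (14) gives $\Lambda^2\le C\bar V/\ell$. At the other times, $\mathcal D\ge c/T$ by (25). By (26), those times form a set of measure at most $CT\alpha\log^2\ell\le CT/\ell$. Since $\Lambda^2\le2\bar V$, we get
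$$
\int_T^{2T}\Lambda^2dt\le CT\bar V/\ell .\tag{27}
$$
Define
$$
\omega=C\Big(\frac{\vartheta\bar V}T+\sqrt{\mathcal D}\,\Lambda+\frac{\Lambda^2}{R^2}\Big).
$$
By (26) and (27), $\int_T^{2T}\omega\,dt\le C(\vartheta+\ell^{-1/2}\log\ell+\ell^{-1/3})\bar V\le C\vartheta\bar V$.

**Step 3: the moments.** For any function $p$ with $0\le p\le1$, Fubini's theorem gives
$$
\Big|\int p\,\tilde z\,dm\Big|=\Big|\int\tilde\sigma(r)\Big(\int_r^\infty p\,dm\Big)r\,dr\Big|\le\|\tilde\sigma\|\,\Lambda .\tag{28}
$$
With $p=1$, (22) follows from (6), (24) and $0\le z_\Gamma\le\varepsilon r^2/t$.

Now let $s=r^2/R^2$ and $p=(1+s)^{-2}$. By (5),
$$
Z_R'=2\int p\,r\,a\,dm=2\int p\,z\,dm+2\int E\,p_r\,dr .
$$
Since $E=\mu-2w+w^2/2$ and $|p_r|\le4r/R^2$,
$$
\int E\,p_r\,dr=\int\big(rp_r+2(1-p)\big)dm+\frac12\int w^2p_r\,dr\ge2\int\frac{s^2\,dm}{(1+s)^2}-\frac{2\Lambda^2}{R^2}.
$$
Here we used $rp_r+2(1-p)=2(3s^2+s^3)/(1+s)^3$. Moreover $z_\Gamma\ge\varepsilon r^2/t-Cr^4/t^2$, so that
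$$
2\int p\,z_\Gamma\,dm\ge\frac{2\varepsilon}t\,Z_R-\frac{CR^2}T\int\frac{s^2\,dm}{(1+s)^2}.
$$
The ratio $R^2/T$ is small, and the last integral is at least $w(R)/4$. Together with (24) and (28), this proves (23).

**Step 4: the scale.** Let $t\in[T,2T]$, and let $I\subset[T,2T]$ be an interval of length $T\ell^{-5/4}$ containing $t$. By (25) and (26), there is $t'\in I$ at which
$$
G^2\le C\,\frac\alpha T\,\ell^{5/4}\log^2\ell .
$$
At this time, $\gamma\le\sqrt\alpha$ and $R^4G^2\le C\bar V\ell^{-1/12}\log^2\ell$. Put $\lambda_1=\lambda(t')$. By (14), $\lambda_1^2\le C\bar V/\ell$. By (15), and because $\lambda^2\log(2+R/\lambda)$ increases with $\lambda$,
$$
c\kappa\bar V\le\lambda_1^2\log(2+R/\lambda_1)\le2\ell\max\{\lambda_1^2,\alpha\bar V\}.
$$
Hence $\lambda_1^2\ge c\kappa\bar V/\ell$.

By (21) and Lemma 2, $u(t')$ is close to $Q_{\lambda_1}$ in $L^1$. Thus $m(\lambda_1/2,t')\le1$ and $m(2\lambda_1,t')\ge3$. On the other hand,
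$$
\int_0^\infty|m(r,t)-m(r,t')|\,dr\le\int_I\int|a|\,dm\,d\tau\le C\sqrt{\bar V}\,\ell^{-5/8}\log\ell<\frac{\lambda_1}4 .
$$
Since $m$ increases with $r$, this forces $\lambda_1/4\le\lambda(t)\le4\lambda_1$. $\square$

The errors in Proposition 8 are small compared with $\bar V$, which might be much larger than $V(T)$. The trap will rule this out. Let $B=4^{\max\{q,\varepsilon+1\}}$, with $q$ as in (11). We say that $T\ge4$ is *tempered* if $V\le B\,V(T)$ on $[T/4,T]$.

**Lemma 9.** *For every $t_0\ge1$ there is a tempered time in $[4t_0,\ Ct_0A(t_0)^{-6}]$.*

*Proof.* Let $h(t)=t^qV(t)$. By (10), $h\le Ct_0^{q+1}$ on $[t_0,4t_0]$. By (11), $h(t_1)\ge c\,t_0^q\,t_1A(t_0)^6$. Take $t_1=Ct_0A(t_0)^{-6}$ with $C$ large. The maximum of $h$ on $[t_0,t_1]$ is then attained at some $T>4t_0$, and such a time is tempered. $\square$

**Proposition 10.** *There is $\vartheta_*>0$ with the following property. Let $T$ be tempered, and set $T_j=2^jT$ and $\vartheta_j=\vartheta(T_j)$. Assume that $\vartheta_j\le\vartheta_*$ for $0\le j\le n$. Then there is an integer $j_0\le C\big(1+\log(T/V(T))\big)$, independent of $n$, such that for $j_0\le j\le n$ and $t\in[T_j,T_{j+1}]$,*
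$$
c\prod_{i=j_0}^{j-1}4^\varepsilon(1-C\vartheta_i)\le\frac{V(t)}{V(T_{j_0})}\le C\prod_{i=j_0}^{j-1}4^\varepsilon(1+C\vartheta_i),\tag{29}
$$
$$
\lambda(t)^2\asymp\frac{V(t)}{\log(t/V(t))}.\tag{30}
$$

*Proof.* Let $\bar V_j$, $\ell_j$, $R_j$ be the quantities attached to $T_j$. Put $x_j=V(T_j)$ and $P_j=\max_{[T_j/4,T_j]}V$. The constants below do not depend on $\vartheta_*$, which is decreased finitely many times.

**Step 1: the trap.** By (22), on $[T_j,T_{j+1}]$,
$$
x_j-C\vartheta_j\bar V_j\le V\le4^\varepsilon(x_j+C\vartheta_j\bar V_j).
$$
For small $\vartheta_*$, this implies $\bar V_j\le\max\{P_j,\ 2\cdot4^\varepsilon x_j\}$. Therefore, if $P_j\le2Bx_j$, then $\bar V_j\le2Bx_j$ and
$$
(1-C\vartheta_j)\,x_j\le V\le4^\varepsilon(1+C\vartheta_j)\,x_j\quad\text{on }[T_j,T_{j+1}],\tag{31}
$$
where we may assume $C\vartheta_*\le1/4$.

The condition $P_j\le2Bx_j$ reproduces itself. Indeed $P_0\le Bx_0$, and $P_1\le\bar V_0\le Bx_0\le\frac43Bx_1$. For $j\ge2$, (31) on the two preceding intervals gives
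$$
P_j\le\tfrac54\big(\tfrac43\big)^24^\varepsilon x_j\le Bx_j .
$$
So (31) holds for all $j\le n$, and the upper bound in (29) follows. We also obtain $\bar V_j\asymp x_j\asymp x_{j+1}$. Hence $|\ell_{j+1}-\ell_j|\le C$, and $R_{j+1}\ge R_j$.

**Step 2: the far field.** By (13) and (7), $Y_4'\le32V+C\sqrt{\mathcal D_\Gamma VY_4}$. Consequently
$$
\sup_{[T,T_{j+1}]}Y_4\le2Y_4(T)+C\int_T^{T_{j+1}}V\,dt+C\Big(\int_T^{T_{j+1}}\sqrt{\mathcal D_\Gamma V}\,dt\Big)^2 .
$$
By (31), $T_ix_i\le(2/3)^{j-i}\,T_jx_j$ for $i\le j$. Using (10) on each dyadic interval, we bound the right-hand side by $C(T^2+T_jx_j)$.

Let $j_1$ be the least integer such that $(3/2)^{j_1}V(T)\ge T$. For $j\ge j_1$ we have $T^2\le T_jx_j$, and so $Y_4\le CT_jx_j$ on $[T_j,T_{j+1}]$. For any $K\ge1$,
$$
\tfrac34x_j\le V\le K\,V_{\sqrt{T_j}}+\frac{Y_4}{KT_j},\qquad V_{\sqrt{T_j}}\le2Z_{R_j}+T_j\,w(R_j).
$$
Choosing $K$ large, we get
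$$
Z_{R_j}+T_j\,w(R_j)\ge c\,x_j\quad\text{on }[T_j,T_{j+1}].\tag{32}
$$

**Step 3: the lower bound.** By (23), the quantity $Z_{R_j}(T_{j+1})+C\vartheta_jx_j$ is at least $Z_{R_j}(t)$ for every $t\in[T_j,T_{j+1}]$. It is also at least $\frac12\int_{T_j}^{T_{j+1}}w(R_j)\,dt$. Averaging (32) in time, we conclude that $Z_{R_j}(T_{j+1})\ge cx_j$.

Let $j_0=j_1+1$ and $\zeta_j=Z_{R_j}(T_j)$. Since $R_j$ increases, $cx_j\le\zeta_j\le x_j$ for $j_0\le j\le n$. Using (23) once more, we find for $j_0\le j<n$
$$
\zeta_{j+1}\ge4^\varepsilon(\zeta_j-C\vartheta_jx_j)\ge4^\varepsilon(1-C\vartheta_j)\,\zeta_j .
$$
This gives the lower bound in (29). Finally, (23) shows that $Z_{R_j}\ge c\bar V_j$ on $[T_j,T_{j+1}]$ for $j_0\le j\le n$. The last part of Proposition 8 then yields (30). $\square$

## 6. Proof of Theorem 1

Global existence was established in Corollary 6. Since half of the mass lies in the disc of radius $\lambda$,
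$$
\|u(t)\|_{L^\infty}\ge4/\lambda^2\ge8/V .\tag{33}
$$

**The case $\varepsilon\le1/2$.** Let $W=\int_0^rz_\Gamma\,d\rho/\rho$. Then $W\le r^2/4t$ and $W_t=-z_\Gamma/2t$. The functional
$$
\mathcal H=\mathcal E_\Gamma+\int\Big(\frac{r^2}{2t}-W\Big)dm
$$
is nonnegative. By (6) and the identity in (8),
$$
\mathcal H'=-\int\Big(a-\frac r{2t}\Big)^2dm-\frac1\varepsilon\|\tilde\sigma\|^2-\frac1{2t}\int\Big(\frac{r^2}{2t}-z_\Gamma\Big)dm .
$$
Let $\Phi(s)=s-1+e^{-s}$, which is convex, and positive for $s>0$. Because $\varepsilon\le1/2$, we have $r^2/2t-z_\Gamma\ge4\,\Phi(r^2/8t)$. Jensen's inequality gives $\mathcal H'\le-8\,\Phi(A/32)/t$, and therefore
$$
\int_1^\infty\Phi\big(A(t)/32\big)\,\frac{dt}t<\infty .
$$
By (11), $A\ge cA(t)^6$ on $[t,2t]$. It follows that $A(t)\to0$, and hence $\vartheta(T)\to0$ as $T\to\infty$.

Lemma 9 provides arbitrarily large tempered times. We may thus apply Proposition 10 with one fixed $T$ and every $n$. Since $\vartheta_j\to0$, (29) gives $V(t)=t^{2\varepsilon+o(1)}$, while (30) describes $\lambda(t)$. By (21), $\mathcal F\to0$, and Lemma 2 gives the convergence in $L^1$.

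By (30) and (31), $\lambda\asymp\lambda(t)$ on $[t/2,t]$, and $\lambda(t)^2=o(t)$. Lemma 3, with $\rho=c\lambda(t)$, and (33) show that $\|u(t)\|_{L^\infty}\asymp\lambda(t)^{-2}$.

If $\varepsilon<1/2$, then $A$ decays like a power of $t$, so that $\vartheta_j\le Cj^{-1/3}$ for large $j$. Using (29) again, we obtain $V(t)=t^{2\varepsilon}\exp\big(O((\log t)^{2/3})\big)$. By (30), the same formula holds for $\lambda(t)^2$.

**The case $\varepsilon>1/2$.** Fix $\theta\le\vartheta_*$ such that $b:=4^\varepsilon(1-C\theta)/2>1$, with $C$ as in (29). Since $A$ is bounded, there are $\eta\in(0,A(1))$ and $L\ge4$ such that $\vartheta(T)\le\theta$ whenever $T\ge L$ and $A\le\eta$ on $[T/L,2T]$. From now on, constants may depend on $\eta$ and $L$.

Let $(t_0,t_1)$ be a connected component of $\{A<\eta\}$, so that $A(t_0)=\eta$. By (11) and Lemma 9, there is a tempered time $T\in[4Lt_0,Ct_0]$, and $A(T)\ge c$.

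Proposition 10 applies to every $n$ such that $T_{n+1}\le t_1$, with $j_0\le C$. By (11), $A(T_{j_0})\ge c$. If $n\ge j_0$, then (29) gives
$$
\eta\ge A(T_n)\ge c\,b^{\,n-j_0}.
$$
Hence $n\le C$, which means that $t_1\le Ct_0$. By (11), $A\ge c$ on $(t_0,t_1)$, with a constant that does not depend on the component.

Thus $\inf A>0$, and $V\asymp t$ by (10). Corollary 6 and (33) give $\|u(t)\|_{L^\infty}\asymp1/t$. This concludes the proof. $\square$

**Remark 2.** Three questions are not answered here. First, radial symmetry is used in an essential way in (17). Without it, one would also have to control the motion of the centre of the profile. Second, for $\varepsilon>1/2$ we prove that the solution stays bounded and tight in self-similar variables, but not that it converges to a self-similar solution. Third, for $\varepsilon<1/2$ we expect $\lambda(t)^2/t^{2\varepsilon}$ to behave like a power of $\log t$. Finding this power would require evaluating the memory term (28) rather than bounding it.
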